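# Wave operators for 2D Schrödinger operators with interactions of finite mass

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V\ge0$ be an integrable function on $\mathbb R^2$, or a finite measure which does not charge sets of capacity zero. We prove that the wave operators for $H=-\Delta+V$ are bounded in $L^p(\mathbb R^2)$ for $1<p<\infty$ and that $e^{-itH}$ satisfies the $L^1$–$L^\infty$ dispersive estimate, with constants depending on $V$ only through its total mass. We also treat signed $V$ whose negative part obeys a Hardy type inequality, together with finitely many point interactions. The wave operators are then bounded for $1<p\le2$, and they are bounded for $2<p<\infty$ exactly when there is no $p$-wave resonance. Boundedness can fail for every $p\ne2$ if the Hardy inequality is dropped or if $L^1$ is replaced by a larger Lorentz space.

## 1 Introduction

The subject of this paper is the operator in $L^2(\mathbb R^2)$ written symbolically as
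$$H=\text{“}-\Delta+V+\sum_{j=1}^N\alpha_j\delta(x-y_j)\text{”}.\tag{1.1}$$
Here $Y=\{y_1,\dots,y_N\}\subset\mathbb R^2$, $\alpha\in\mathbb R^N$, $0\le N<\infty$, and $V=V_+-V_-$ is a real measure of finite mass $|V|(\mathbb R^2)$, for example an integrable function. The mass is unchanged by translations and by the scaling $V\to\kappa^2V(\kappa\,\cdot)$, and it imposes no rate of decay and no regularity. We show that for $N=0$ and $V\ge0$ the mass alone, however large, controls the $L^p$ norms of the wave operators and the decay of $e^{-itH}$. For signed $V$ and $N\ge0$ we determine the exact range of $p$.

We first make (1.1) precise. Functions in $H^1(\mathbb R^2)$ are taken quasi-continuous, and $\langle x\rangle=(1+|x|^2)^{1/2}$.

**Assumption 1.1.** (a) The measure $|V|$ is finite, vanishes on sets of capacity zero, and satisfies $\int_{|x-y_j|<1}\log^2|x-y_j|\,d|V|<\infty$ for every $j$.

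(b) There are $\beta<1$ and $C$ such that
$$\int|u|^2dV_-\le\beta\|\nabla u\|_2^2+C\|\langle x\rangle^{-1}u\|_2^2,\qquad u\in H^1(\mathbb R^2).\tag{1.2}$$

Let $H_0=-\Delta$. Let $\mathcal G_z(x)=\frac i4H_0^{(1)}(z|x|)$ be the kernel of $(H_0-z^2)^{-1}$, $\operatorname{Im}z>0$, extended by continuity to real $z\neq0$. For $\kappa>0$ let $\Gamma(\kappa)$ be the matrix with diagonal entries $\alpha_j+(\log(\kappa/2)+\gamma)/2\pi$, $\gamma$ being Euler's constant, and off-diagonal entries $-\mathcal G_{i\kappa}(y_j-y_k)$. For $u=u_\kappa+\sum q_j\mathcal G_{i\kappa}(\cdot-y_j)$ with $u_\kappa\in H^1\cap L^2(|V|)$ and $q\in\mathbb C^N$, define $\mathfrak h(u)$ by
$$\mathfrak h(u)+\kappa^2\|u\|_2^2=\|\nabla u_\kappa\|_2^2+\kappa^2\|u_\kappa\|_2^2+(\Gamma(\kappa)q,q)+\int|u|^2dV .$$
This does not depend on $\kappa$, and for $V=0$ it is the form of the point interaction operator $H_{\alpha,Y}$ ([1, 20]). Since $0<\mathcal G_{i\kappa}\le\mathcal G_i$ for $\kappa\ge1$, Assumption 1.1 gives $\int|u|^2dV_-\le\beta'\|\nabla u_\kappa\|_2^2+C\|u_\kappa\|_2^2+C|q|^2$ with $\beta'<1$. The least eigenvalue of $\Gamma(\kappa)$ tends to $\infty$ with $\kappa$. Hence for some $\kappa_0$ and all $\kappa\ge\kappa_0$
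$$\|\nabla u_\kappa\|_2^2+\kappa^2\|u_\kappa\|_2^2+|q|^2+\int|u|^2d|V|\le C\big(\mathfrak h(u)+\kappa^2\|u\|_2^2\big).\tag{1.3}$$
So $\mathfrak h$ is closed and semibounded, and $H$ is the associated selfadjoint operator.

The operator $H$ is real and local. If $\chi$ is smooth, bounded with its derivatives and constant near each $y_j$, then $\chi D(H)\subset D(H)$ and $[H,\chi]=-2\nabla\chi\cdot\nabla-\Delta\chi$. Thus $H$ acts on the space $D_{\rm loc}$ of functions $u$ such that $\chi u\in D(H)$ for all such $\chi$ of compact support.

We write $[u]_E=(|E|^{-1}\int_E|u|^2)^{1/2}$ and $A(r)=\{r\le|x|<2r\}$, and $D(x,r)$ is the disc with centre $x$ and radius $r$. A *$p$-wave resonance* is a solution $\psi\in D_{\rm loc}$ of $H\psi=0$ such that
$$\big[\psi-b\cdot x/|x|^2\big]_{A(r)}=o(1/r)\quad(r\to\infty)\tag{1.4}$$
for some $b\in\mathbb C^2\setminus\{0\}$. The wave operators are the strong limits $W^\pm=\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}$. We call $H$ *repulsive* if $N=0$ and $V\ge0$. Our main result reads as follows.

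**Theorem 1.2.** *Under Assumption 1.1, $W^\pm$ exist and are complete, and the spectrum of $H$ in $(0,\infty)$ is purely absolutely continuous. Moreover:*

1. *Suppose that $H$ is repulsive and $V(\mathbb R^2)\le M$. Then $W^\pm$ are unitary and*
$$\|W^\pm u\|_p+\|(W^\pm)^*u\|_p\le C(p,M)\|u\|_p,\qquad 1<p<\infty .$$
2. *Under the same condition, $\|e^{-itH}u\|_\infty\le C(M)|t|^{-1}\|u\|_1$ for all $t\ne0$.*
3. *Suppose that $H$ has no $p$-wave resonance. Then $W^\pm$ are bounded in $L^p(\mathbb R^2)$ for $1<p<\infty$.*
4. *Suppose that $H$ has a $p$-wave resonance. Then $W^\pm$ are bounded in $L^p(\mathbb R^2)$ for $1<p\le2$ and unbounded for $2<p<\infty$.*

The next theorem shows that $L^1$ cannot be enlarged in the Lorentz scale and that (1.2) cannot be omitted.

**Theorem 1.3.** *There are bounded smooth real functions $V_1,V_2$, with $0\le V_1\in L^{1,q}(\mathbb R^2)$ for all $q>1$ and $V_2\in L^1(\mathbb R^2)$, such that the wave operators for $-\Delta+V_1$ and $-\Delta+V_2$ exist and are unbounded in $L^p(\mathbb R^2)$ for every $p\in(1,\infty)\setminus\{2\}$.*

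**Remark 1.4.** (1) In the repulsive case $f(H)=W^\pm f(H_0)(W^\pm)^*$. So the $L^p$–$L^q$ norms of $f(H)$ and $f(H_0)$ are comparable for all Borel functions $f$ and $1<p,q<\infty$, with constants depending only on $p,q,M$. The constants come from a compactness argument and are not explicit.

(2) Inequality (1.2) holds if $V_-\le C\langle x\rangle^{-2}$. By Trudinger's inequality on dyadic annuli, it holds if $\int V_-\log(2+\langle x\rangle^2V_-)\,dx<\infty$. It also holds for $\delta$-interactions of bounded strength on compact smooth curves. The operator $H$ may have infinitely many negative eigenvalues.

The earlier results in two dimensions that we know of concern either rapidly decaying potentials or pure point interactions.

1. If $|V|\le C\langle x\rangle^{-6-\varepsilon}$ and zero is regular, $W^\pm$ are bounded for $1<p<\infty$ ([21, 12]). Under suitable decay this remains true if there is only an $s$-wave resonance or only an eigenvalue at zero ([9]).
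2. Statements (3) and (4) are due to Yajima when $V=0$ ([22], after [7]), and when $N=0$, $\langle x\rangle^2V\in L^{4/3}$ and $\langle x\rangle^{8+\varepsilon}V\in L^1$ ([23]).
3. Cheng, Miao and Yao [5] obtain the bounds for $|V|\le C\langle x\rangle^{-8-\varepsilon}$ and settle the cases $p=1,\infty$. In particular $W^\pm$ are unbounded at both end points if $0\le V\in C_0^\infty$, $V\ne0$. So the range in statement (1) is sharp, and statement (2) cannot be deduced from end point bounds on $W^\pm$.
4. The dispersive estimate was proved by Schlag [18] when $|V|\le C\langle x\rangle^{-3-\varepsilon}$ and zero is regular.

Scaling invariant results are known in three dimensions: see [2] for the dispersive estimate, and [3] for wave operators of small potentials. Even the absence of positive eigenvalues needs a proof in our class. The theorem of Koch and Tataru [15] requires more than local integrability, and unique continuation fails for general $L^1$ potentials ([13]).

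Finite mass gives no expansion of the resolvent at zero energy. We use the following description of resonances in its place. For $0<a<1$ put
$$\|u\|_{(a)}=\sup_{r\ge1}r^a[u]_{D(0,r)},\qquad Z=\{\psi\in D_{\rm loc}:H\psi=0,\ \|\psi\|_{(a)}<\infty\}.$$

**Theorem 1.5.** *(1) The space $Z$ is finite dimensional. If $v\in D(H)$ is supported in $D(0,\rho)$, $\rho\ge1$, then $\|v-\psi\|_{(a)}\le C\rho^{1+a}\|Hv\|_2$ for some $\psi\in Z$.*

*(2) Every $\psi\in Z$ satisfies (1.4) for some $b\in\mathbb C^2$, and $[\psi]_{A(r)}=O(r^{-2})$ if $b=0$. Thus $Z$ is independent of $a$, and its non-zero elements are the $p$-wave resonances and the zero energy eigenfunctions.*

In Section 2 we prove Theorem 1.5, starting from an inequality which bounds $H+\Delta$ at all scales by one finite measure. In Section 3 we derive a limiting absorption principle and a product decomposition of $W^-$, both uniform over dyadic energy intervals. Section 4 sums these pieces and proves Theorem 1.2. Section 5 constructs the examples, and the Appendix contains a unique continuation lemma. The operator $K$ of §3.4 and the idea of superposing its translates come from [7, 22, 23]. Inversion in a Wiener algebra of operator valued functions is modelled on [2].

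## 2 Proof of the results on resonances

Put $Y_*=\emptyset$ if $H$ is repulsive and $Y_*=Y\cup\{0\}$ otherwise, and let
$$\nu=|V|+\sum_{y\in Y_*}\delta_y .$$
Theorem 1.5 and Lemma 2.3 are not needed for repulsive $H$. *All other constants in Sections 2 and 3 and in §§4.1–4.2 depend on a repulsive $H$ only through $M$.*

We write $\langle u,v\rangle=\int uv$, $(u,v)=\langle u,\bar v\rangle$, $[u]_{x,r}=[u]_{D(x,r)}$ and
$$\|u\|_{x,r}=[u]_{x,r}+r^2[Hu]_{x,r},\qquad\{v\}_{x,r}=\sum_{k=0}^2r^k[\nabla^kv]_{x,r}.$$

### 2.1 Local estimates

We call $D(x,r)$ *clear* if $D(x,8r)\cap Y_*=\emptyset$. A *cutoff* for $D(x,r)$ is a real $\chi\in C_0^\infty(D(x,2r))$ which equals $1$ on $D(x,r)$ and satisfies $|\nabla^k\chi|\lesssim r^{-k}$ and $\operatorname{dist}(\operatorname{supp}\nabla\chi,Y_*)\gtrsim r$. Every disc has a radial cutoff, with constants depending only on $N$.

**Lemma 2.1.** *Let $u\in D_{\rm loc}$.*

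1. *If $D(x,r)$ is clear, then $r[\nabla u]_{x,r}\lesssim\|u\|_{x,2r}$ and $\int_{D(x,r)}|u|\,d|V|\lesssim|V|(D(x,2r))\,\|u\|_{x,2r}$.*
2. *If $\chi$ is a cutoff for $D(x,r)$, then $\|\chi u\|_2+r^2\|H\chi u\|_2\lesssim r\|u\|_{x,3r}$.*
3. *If $D(x,r)$ is clear or $r\le1$, then $\|u(x+r\,\cdot)\|_{H^s(D(0,1))}\le C_s\|u\|_{x,3r}$ for $s<1$. Hence $[u]_{x,r'}\le C_a(r/r')^a\|u\|_{x,3r}$ for $r'\le r$ and $0<a<1$.*
4. *For all $r>0$ and all compactly supported $v\in H^2$,*
$$|\langle(H+\Delta)u,v\rangle|\le C\int\|u\|_{y,r}\{v\}_{y,r}\,d\nu(y).\tag{2.1}$$

*Proof.* (1) By (1.2), $\mathfrak h(v)+c_1r^{-2}\|v\|_2^2$ dominates $\|\nabla v\|_2^2+\int|v|^2d|V|$ for $v\in H_0^1(D(x,2r))\cap L^2(|V|)$, if $c_1$ is large. Rescale so that $r=1$. The identity $\mathfrak h(\chi u)=\operatorname{Re}(Hu,\chi^2u)+\|u\nabla\chi\|_2^2$ bounds $\nabla u$ on $D(x,3/2)$.

Now let $\chi\in C_0^\infty(D(x,3/2))$ equal $1$ on $D(x,1)$ and put $f=(H+c_1)\chi u$, so that $\|f\|_2\lesssim\|u\|_{x,2}$. Let $v_0\in H_0^1(D(x,2))$ solve $(-\Delta+c_1)v_0=f$. Then $\|v_0\|_\infty\lesssim\|f\|_2$, and $w=\chi u-v_0$ satisfies $\mathfrak h(w)+c_1\|w\|_2^2=-\int v_0\bar w\,dV$. Therefore
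$$\int|\chi u|^2d|V|\lesssim\int|v_0|^2d|V|\lesssim|V|(D(x,2))\|f\|_2^2 ,$$
and Schwarz's inequality gives the second bound.

(2) Cover $\operatorname{supp}\nabla\chi$ by clear discs of radius comparable to $r$ and use (1).

(3) For clear discs use (1). If $r\le1$, apply (1.3) with $\kappa=\kappa_0/r$ to $\chi u$, and use (2) and $\mathcal G_{i\kappa_0}\in H^s$. The last claim follows from $H^{1-a}\subset L^{2/a}$.

(4) Let $\rho=r/10$ and suppose first that $v$ is supported in $D(x,\rho)$. We claim that the left side is $\lesssim\nu(D(x,8\rho))\|u\|_{x,2\rho}\{v\}_{x,\rho}$. If the disc is clear, then $(H+\Delta)u=uV$ on it, and the claim follows from (1) and $\|v\|_\infty\lesssim\{v\}_{x,\rho}$. Otherwise $\nu(D(x,8\rho))\ge1$, and we apply Schwarz's inequality to $\langle Hu,v\rangle+\langle u,\Delta v\rangle$. A partition of unity at scale $\rho$ now gives (2.1). ∎

By truncation, (2.1) extends to $v\in H^2_{\rm loc}$ with $\{v\}_{y,r}\to0$ at infinity, provided $\|u\|_{y,r}$ is bounded in $y$.

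### 2.2 Proof of Theorem 1.5

(1) Let $A_k=A(2^k)$, $A_k^*=A_{k-1}\cup A_k\cup A_{k+1}$ and $m_k=|V|(A_k^*)$, so that $\sum_{k\ge0} m_k<\infty$. Put
$$\|f\|_*=\|f\|_{L^2(D(0,1))}+\sup_{k\ge0}2^{(2+a)k}[f]_{A_k}.$$
Let $\mathcal X$ be the Banach space of $u\in D_{\rm loc}$ with $\|u\|_{(a)}+\|Hu\|_*<\infty$.

Take $u\in\mathcal X$, a large integer $L$ and a cutoff $\chi$ for $D(0,2^L)$. Set $w=(1-\chi)u$ and $F=\Delta w$. By Lemma 2.1 (1), $F$ is a measure carried by $|x|\ge2^L$, and
$$|F|(A_l)\le Cm_l[w]_{A_l^*}+C2^{-al}\|Hu\|_*+C_L1_{l\le L+1}\|u\|_{0,2^{L+3}}.\tag{2.2}$$
In particular $|F|(A_l)=O(2^{-al})$. Identify $\mathbb R^2$ with $\mathbb C$. For $y\in A_l$ the quadratic mean of $\log|1-y/x|$ over $x\in A_k$ is $O(c_{l-k})$, where $c_n=2^n$ for $n\le0$ and $c_n=1+n$ for $n>0$.

The function $w-(2\pi)^{-1}\log|\cdot|*F$ is harmonic with logarithmic growth, hence constant. Since $[w]_{A_k}\to0$, both this constant and $F(\mathbb R^2)$ vanish. Thus
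$$w(x)=\frac1{2\pi}\int\log|1-y/x|\,dF(y),\qquad[w]_{A_k}\lesssim\sum_{l\ge L}c_{l-k}|F|(A_l).\tag{2.3}$$
Insert (2.2) and use $\sum c_n2^{-an}<\infty$. For large $L$ the terms containing $m_l$ can be absorbed, and we get
$$\|u\|_{(a)}\lesssim\|Hu\|_*+\|u\|_{L^2(D(0,2^{L+3}))}.$$
The restriction map from $\mathcal X$ to $L^2(D(0,2^{L+3}))$ is compact by Lemma 2.1 (3). So $H$ has finite dimensional kernel and closed range on $\mathcal X$, and $\operatorname{dist}(u,Z)\lesssim\|Hu\|_*$. For the given $v$ we have $\|Hv\|_*\lesssim\rho^{1+a}\|Hv\|_2$.

(2) Take $u=\psi\in Z$, and put $n_k=2^k[w]_{A_k}$ and $n_k^*=n_{k-1}+n_k+n_{k+1}$. Then (2.2) reads
$$2^l|F|(A_l)\le Cm_ln_l^*+C_\psi1_{l\le L+1}.\tag{2.4}$$
Let $\sigma_k=\min(1,2^{(1-a)(J-k)})$. Then $\sup\sigma_kn_k<\infty$ and $\sigma_k2^{k-l}c_{l-k}\lesssim\sigma_l$. Enlarge $L$ so that $\sum_{l\ge L}m_l$ is small. Then (2.3) and (2.4) bound $\sup\sigma_kn_k$ independently of $J$. Hence $n_k$ is bounded and $\int|y|\,d|F|<\infty$.

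Put $b=-(2\pi)^{-1}\int y\,dF$. For $y\in A_l$ the quadratic mean of $\log|1-y/x|+x\cdot y/|x|^2$ over $A_k$ is $O(\min(4^{l-k},2^{l-k}))$. So
$$2^k\big[w-b\cdot x/|x|^2\big]_{A_k}\lesssim\sum_{l\ge L}\min(1,2^{l-k})\,2^l|F|(A_l)\longrightarrow0 ,$$
which is (1.4). If $b=0$, the left side is $n_k$. We repeat the absorption with $\sigma_k=2^{\min(k,J)}$, which satisfies $\sigma_k\min(1,2^{l-k})\le\sigma_l$, and obtain $n_k=O(2^{-k})$. ∎

### 2.3 Two consequences

**Lemma 2.2.** *Suppose that $H$ is repulsive or has no $p$-wave resonance, and let $0<a<1$. If $u,u_1\in D_{\rm loc}$ and $u=\rho^2Hu_1$, then*
$$[u]_{x,r}\le C(\rho/r)^a\big(\|u\|_{x,C\rho}+[u_1]_{x,C\rho}\big),\qquad x\in\mathbb R^2,\ 0<r\le\rho .$$

*Proof.* Normalize the last factor to be $1$. Let $\ell=c(1+|x|)$, with $c$ so small that Lemma 2.1 (3) applies to $D(x,s)$ for all $s\le\ell$. That lemma proves the claim if $\rho\le3\ell$ or if $H$ is repulsive.

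Let $\rho>3\ell$. Take a cutoff $\chi$ for $D(0,C_1\rho)$, where $C_1$ is so large that this disc contains $D(x,\rho)$ and $D(0,1)$. Put $v=\chi u$. By Lemma 2.1 (2) and Theorem 1.5, $\|v-\psi\|_{(a)}\lesssim\rho^a$ for some $\psi\in Z$, and $[\psi]_{A(s)}\lesssim s^{-2}\|\psi\|_2$. Hence
$$|(v-\psi,\psi)|\lesssim\rho^a\|\psi\|_2,\qquad|(v,\psi)|=\rho^2|(u_1,[H,\chi]\psi)|\lesssim\|\psi\|_2 .$$
Thus $\|\psi\|_2\lesssim\rho^a$ and $\|v\|_{(a)}\lesssim\rho^a$. This proves the claim for $r\ge\ell$, because then $D(x,r)\subset D(0,Cr)$. For $r<\ell$, Lemma 2.1 (3) gives $[u]_{x,r}\lesssim(\ell/r)^a\|u\|_{x,3\ell}$. Here $[u]_{x,3\ell}\lesssim(\rho/\ell)^a$ and $\ell^2[Hu]_{x,3\ell}\lesssim\ell\rho[Hu]_{x,\rho}\lesssim1$. ∎

**Lemma 2.3.** *Let $\rho_n\to\infty$, $\rho_n^2\zeta_n\to\zeta\ne0$ and $u_n\in D_{\rm loc}$. Suppose that $[u_n]_{0,3\rho_n}$ is bounded, that $\rho_n^2[(H-\zeta_n)u_n]_{0,3\rho_n}\to0$, and that $u_n(\rho_n\cdot)\to0$ in $L^2_{\rm loc}(\mathbb R^2\setminus\{0\})$. Then $[u_n]_{0,\rho_n}\to0$.*

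*Proof.* Let $v_n=\chi_nu_n$ with a cutoff $\chi_n$ for $D(0,\rho_n)$. By Lemma 2.1, $\|Hv_n\|_2=O(1/\rho_n)$ and $\|(H-\zeta_n)v_n\|_2=o(1/\rho_n)$. Theorem 1.5 with $a=1/2$ gives $\psi_n\in Z$ with
$$\|v_n-\psi_n\|_{L^2(D(0,r))}\lesssim(r\rho_n)^{1/2},\qquad r\ge1 .$$
Since $(Hv_n,\psi_n)=0$, we have $\zeta_n(v_n,\psi_n)=o(1)$, that is, $(v_n,\psi_n)=o(\rho_n^2)$. For any $\delta>0$, the disc $D(0,\delta\rho_n)$ contributes $O(\delta^{1/2}\rho_n^2)$ to $(v_n,v_n-\psi_n)$ and its complement contributes $o(\rho_n^2)$. So $\|v_n\|_2^2=o(\rho_n^2)$. ∎

## 3 Preliminaries for the proof of Theorem 1.2

Complex conjugation exchanges $W^+$ and $W^-$, so we study only $W=W^-$. We put $\hat u(\xi)=(2\pi)^{-1}\int e^{-ix\xi}u\,dx$ and $\tau_yu=u(\cdot-y)$, and $\mathcal D_*$ is the space of $u$ with $\hat u\in C_0^\infty(\mathbb R^2\setminus\{0\})$.

The change of variable $x\to\kappa x$ turns $\kappa^{-2}H$ into an operator which we call *$H$ at scale $\kappa$* and denote again by $H$. We transport $Y_*$ and $\nu$ by the same map. The mass of $\nu$ does not change, and neither do Lemma 2.1 (1), (2), (4) and Lemma 2.2. In §§3.1–3.4 we work at an arbitrary scale, and the estimates are uniform in $\kappa$.

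### 3.1 The resolvent away from the real axis

Let $R(\zeta)=(H-\zeta)^{-1}$, $R_0(\zeta)=(H_0-\zeta)^{-1}$ and $B=R(i)-R_0(i)$. The letters $Q,Q'$ denote the unit lattice squares and $d$ denotes distance. We regard an operator $T$ as the matrix with entries $T_{QQ'}=1_QT1_{Q'}$. Let $X$ be the space with norm $\sup_Q\|u\|_{L^2(Q)}$.

**Lemma 3.1.** *(1) The wave operators exist and are complete.*

*(2) For $\zeta$ in a compact subset of $\mathbb C\setminus\mathbb R$, $\|R(\zeta)_{QQ'}\|\le Ce^{-cd(Q,Q')}$. Hence $R(\zeta)$ maps $X$ into $X\cap D_{\rm loc}$.*

*(3) We have*
$$\|B_{QQ'}\|\le C\int e^{-cd(y,Q)-cd(y,Q')}d\nu(y),\qquad\sum_{Q,Q'}\|B_{QQ'}\|\le C.\tag{3.1}$$

*Proof.* (1) We may use the original scale. Let $R$ and $R_Y$ be the resolvents of $H$ and $H_{\alpha,Y}$ at $-\kappa^2$, with $\kappa$ large, and let $\iota$ embed the form domain in $L^2(|V|)$. The function $w=(R-R_Y)f$ satisfies $\mathfrak h(w)+\kappa^2\|w\|_2^2=-\int(R_Yf)\bar w\,dV$. So $\|\iota Rf\|\lesssim\|\iota R_Yf\|$ by (1.3). The difference $R_Y-R_0(-\kappa^2)$ has range in the span of the $\mathcal G_{i\kappa}(\cdot-y_j)$, so $\iota R_Y$ is Hilbert–Schmidt by Assumption 1.1 (a). Therefore $R-R_Y=-(\iota R_Y)^*(\operatorname{sgn}V)\iota R$ is of trace class, and the Kuroda–Birman theorem applies.

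(2) We follow Combes and Thomas [6]. Choose a bounded smooth function $h$ of the distance to the centre of $Q'$ such that $h=0$ on $Q'$, $h\ge\varepsilon d(Q,Q')-C$ on $Q$, $|\nabla h|+|\nabla^2h|\le C\varepsilon$, and $\nabla h=0$ within distance $10$ of $Y_*$. For $u=R(\zeta)f$, Lemma 2.1 (1) gives $\|[H,e^h]u\|_2\le C\varepsilon(\|e^hu\|_2+\|e^hf\|_2)$. Since $|\operatorname{Im}\zeta|\,\|e^hu\|_2\le\|(H-\zeta)e^hu\|_2$, we obtain $\|e^hu\|_2\lesssim\|e^hf\|_2$ for small $\varepsilon$.

(3) We have $\langle Bf,g\rangle=-\langle(H+\Delta)R(i)f,R_0(i)g\rangle$. Apply (2.1) with $r=1$, and then (2). ∎

### 3.2 Uniform limiting absorption principle

Let $I=[1/4,4]$.

**Lemma 3.2.** *We have $\|R(\lambda^2+i\varepsilon)_{QQ'}\|\le C$ for all $Q,Q'$, $\lambda\in I$ and $0<\varepsilon\le1$.*

*Proof.* Suppose not. Then there are operators $H_n$, which are either our fixed $H$ at scales $\kappa_n$ or repulsive operators of mass at most $M$, numbers $\zeta_n=\lambda_n^2+i\varepsilon_n$, and $u_n\in D(H_n)$ with the following properties. The function $f_n=(H_n-\zeta_n)u_n$ is supported in a unit square, $\|f_n\|_2\to0$, and $\sup_y[u_n]_{y,1}=1$. After translations we may assume $[u_n]_{0,1}\ge1/2$.

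We have $\varepsilon_n\|u_n\|_2^2=|\operatorname{Im}(f_n,u_n)|\to0$, and so $\varepsilon_n\to0$. Along a subsequence $\lambda_n\to\lambda$, $u_n\to u\in X$ weakly in $L^2_{\rm loc}$, and the measures $\nu_n$ converge vaguely to a finite measure $\nu_\infty$. Put
$$F_n=-(\Delta+\zeta_n)u_n=f_n-(H_n+\Delta)u_n,\qquad F=-(\Delta+\lambda^2)u .$$
By (2.1), $|\langle F_n,v\rangle|\lesssim\sup_y\{v\}_{y,1}$, and $F_n\to F$ as distributions. Hence $\langle F_n,v_n\rangle\to\langle F,v\rangle$ whenever $\sup_y\{v_n-v\}_{y,1}\to0$ and $\{v\}_{y,1}\to0$ at infinity.

Let $g\in C_0^\infty$. The last remark applies to $v_n=R_0(\zeta_n)g$ and to $v_n=R_0(\bar\zeta_n)g$, because the kernels are uniformly $O(|x|^{-1/2})$. Now $\langle F_n,R_0(\zeta_n)g\rangle=\langle u_n,g\rangle$, while
$$|\langle F_n,R_0(\bar\zeta_n)g\rangle-\langle u_n,g\rangle|\le2\varepsilon_n\|u_n\|_2\|R_0(\bar\zeta_n)g\|_2\lesssim\varepsilon_n^{1/2}\|u_n\|_2\to0 .$$
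Therefore
$$u=\mathcal G_\lambda*F=\mathcal G_{-\lambda}*F.\tag{3.2}$$
We show that $u_n\to0$ strongly in $L^2_{\rm loc}$, which is a contradiction.

(a) Suppose that the $H_n$ are repulsive or that $\inf\kappa_n>0$. By Lemma 2.1 (3), $u_n\to u$ strongly in $L^2_{\rm loc}$. Passing to the limit in (2.1) gives
$$|\langle F,v\rangle|\le C\int[u]_{y,r}\{v\}_{y,r}\,d\nu_\infty(y),\qquad v\in C_0^\infty,\ 0<r\le1 .$$
Lemma A of the Appendix shows that $u=0$.

(b) Suppose that $\kappa_n\to0$, and let $x_n$ be the image of the origin. For each $\delta>0$, the $\nu_n$-mass outside $D(x_n,\delta)$ tends to $0$. If $|x_n|\to\infty$, then $F=0$ by (2.1), so $u=0$, and the convergence is strong by Lemma 2.1 (3).

Otherwise we may assume $x_n\to x_*$. Then the convergence is strong away from $x_*$, and $F$ is supported at $x_*$. As $F\in H^{-2}_{\rm loc}(\mathbb R^2)$, we have $F=c\,\delta_{x_*}$. Now (3.2) forces $c=0$ and $u=0$. Lemma 2.3 with $\rho_n=1/\kappa_n$ gives strong convergence near $x_*$ too. ∎

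Since the scale is arbitrary, the spectrum in $(0,\infty)$ is purely absolutely continuous. A repulsive $H$ is non-negative and injective, so its wave operators are unitary.

### 3.3 Dependence on the energy

With $\mu=\zeta-i$, put
$$\mathcal R(\zeta)=\mu+\mu^2R(\zeta)=(\mu^{-1}-R(i))^{-1},$$
and define $\mathcal R^0(\zeta)$ in the same way from $H_0$. Then
$$\mathcal R=\mathcal R^0+\mathcal R^0B\mathcal R=\mathcal R^0+\mathcal RB\mathcal R^0,\tag{3.3}$$
$$\mathcal R(\zeta)-\mathcal R(\zeta')=(1+\mathcal R(\zeta)B)\big(\mathcal R^0(\zeta)-\mathcal R^0(\zeta')\big)(1+B\mathcal R(\zeta')).\tag{3.4}$$
As $\varepsilon\downarrow0$, the entries of $\mathcal R^0(\lambda^2+i\varepsilon)$ converge uniformly in $Q$, $Q'$ and $\lambda\in I$. By (3.1), (3.4) and Lemma 3.2, so do those of $\mathcal R(\lambda^2+i\varepsilon)$. We denote the limits by $\mathcal R^0_\lambda$ and $\mathcal R_\lambda$. They satisfy (3.3) and (3.4).

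The function $e^{-is}H_0^{(1)}(s)$ is a symbol of order $-1/2$ at infinity. So, with $d=d(Q,Q')$,
$$(\mathcal R^0_\lambda)_{QQ'}=e^{i\lambda d}\langle d\rangle^{-1/2}a_{QQ'}(\lambda),\qquad\|\partial_\lambda^na_{QQ'}\|\le C_n\ \text{ near }I.\tag{3.5}$$

For a function $m$ on an interval with values in a Banach space, let $\|m\|_{A^\sigma}$ be the infimum of $\int(1+|s|)^\sigma\|k(s)\|\,ds$ over all representations $m(\lambda)=\int e^{i\lambda s}k(s)\,ds$ on that interval. This norm is submultiplicative. The interval is $I$ unless stated otherwise.

**Lemma 3.3.** *For $0\le\sigma<1/2$, $\ \sup_{Q,Q'}\|(\mathcal R_\lambda)_{QQ'}\|_{A^\sigma}\le C_\sigma$.*

*Proof.* By (3.5), the entries of $\mathcal R^0_\lambda$ are bounded in $A^{1/2}$. Let $\chi\in C_0^\infty(\mathbb R)$ equal $1$ on $[-1,1]$, and let $\lambda_0\in I$ and $\delta\le1$. The $A^\sigma$ norm of $\chi((\lambda-\lambda_0)/\delta)(e^{i\lambda s}-e^{i\lambda_0s})$ is $O(\delta^{1-\sigma}|s|)$ for $|s|\le1/\delta$ and $O(|s|^\sigma)$ otherwise. In both cases it is $O(\delta^{1/2-\sigma}|s|^{1/2})$. So on $I_\delta=I\cap[\lambda_0-\delta,\lambda_0+\delta]$ the entries of $\mathcal R^0_\lambda-\mathcal R^0_{\lambda_0}$ are $O(\delta^{1/2-\sigma})$ in $A^\sigma$.

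The matrix $S=1+\mathcal R_{\lambda_0}B$ has bounded row sums $\sum_{Q'}\|S_{QQ'}\|$, and it inverts $1-\mathcal R^0_{\lambda_0}B$ by (3.3). Hence
$$\mathcal R_\lambda=S\mathcal R^0_\lambda+T_\lambda\mathcal R_\lambda,\qquad T_\lambda=S(\mathcal R^0_\lambda-\mathcal R^0_{\lambda_0})B .$$
By (3.1), $\sup_Q\sum_{Q'}\|(T_\lambda)_{QQ'}\|_{A^\sigma(I_\delta)}\le1/2$ for a fixed small $\delta$. The series $\sum_nT_\lambda^nS\mathcal R^0_\lambda$ gives the bound on $I_\delta$, and a partition of unity gives it on $I$. ∎

### 3.4 Stationary representation and product decomposition

For $\lambda=|\xi|\in I$ put $e_\xi(x)=e^{ix\xi}$, $\mu=\lambda^2-i$ and $\varphi_\xi=(1+\mathcal R_\lambda B)e_\xi$. These functions are uniformly bounded in $X$.

**Lemma 3.4.** *We have $\varphi_\xi=\mu R(i)\varphi_\xi$, $H\varphi_\xi=\lambda^2\varphi_\xi$ and*
$$\varphi_\xi=e_\xi-\mathcal G_\lambda*F_\xi,\qquad F_\xi=(H+\Delta)\varphi_\xi.\tag{3.6}$$
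*For compactly supported $g\in L^2$, $\ \widehat{W^*g}(\xi)=(2\pi)^{-1}(g,\varphi_\xi)$.*

*Proof.* Let $\zeta=\lambda^2+i\varepsilon$. By Lemma 3.1 (2), the resolvent identities hold on $X$. As $-i\varepsilon R_0(\zeta)e_\xi=e_\xi$, (3.3) shows that $-i\varepsilon R(\zeta)e_\xi\to\varphi_\xi$ in $X$, uniformly in $\xi$. The identity $(\zeta-i)R(i)R(\zeta)=R(\zeta)-R(i)$ then gives the first two claims.

By (3.3), $\varphi_\xi-e_\xi=\mathcal R^0_\lambda h=\mu h+\mu^2\mathcal G_\lambda*h$ with $h=B\varphi_\xi\in L^1$. Hence $F_\xi=\mu(\Delta+\lambda^2)h-\mu^2h$, and (3.6) follows.

Finally, $W^*g$ is the weak limit of $\varepsilon\int_{-\infty}^0e^{\varepsilon t}e^{itH_0}e^{-itH}g\,dt$. For each real $E$ and almost every $\xi$,
$$\varepsilon\int_{-\infty}^0e^{\varepsilon t+itE}\,\widehat{e^{-itH}g}(\xi)\,dt=(2\pi)^{-1}\big(g,-i\varepsilon R(E+i\varepsilon)e_\xi\big).$$
Both sides are continuous in $E$ for almost every $\xi$. So we may put $E=|\xi|^2$ and let $\varepsilon\to0$. ∎

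Define
$$Kf(x)=\frac1{2\pi}\int\mathcal G_{|\xi|}(x)\hat f(\xi)\,d\xi,\qquad f\in\mathcal D_* .$$
This operator commutes with dilations. It is essentially a Hilbert transform in the variable $|x|^2$, and it is bounded in $L^p$ for $1<p<\infty$ ([7]; [22, Lemma 3.2]).

Let $P_j=\eta(2^{-j}|D|)$, where $\eta\in C_0^\infty((1/2,2))$ and $\sum_{j\in\mathbb Z}P_j=1$. Put $\omega(x)=\langle x\rangle^{-5}$, $\omega_l(x)=4^l\omega(2^lx)$ and $k_\pm=\max(\pm k,0)$. Let $\Lambda$ be the sum of $\nu\otimes\nu$ and the image of $\nu$ under $z\mapsto(z,z)$.

**Lemma 3.5.** *Let $0<\sigma<1/2$. Let $a=1$, or let $0<a<1$ if $H$ is repulsive or has no $p$-wave resonance. For each $k\in\mathbb Z$ there is a scalar function $t_k(\lambda;y,y')$ such that*
$$P_k(W-1)P_0f=-\iint P_k\tau_yK\,t_k(|D|;y,y')\,\tau_{-y'}P_0f\,dy\,dy',\qquad f\in\mathcal D_*,\tag{3.7}$$
$$\|t_k(\cdot\,;y,y')\|_{A^\sigma}\le C2^{ak_+}\iint\omega_{k_+}(y-z)\,\omega(y'-z')\,d\Lambda(z,z').\tag{3.8}$$

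*Proof.* Take an even Schwartz function $s$ with $s*e_\xi=e_\xi$ for $|\xi|\le2$, and put $s_l=4^ls(2^l\cdot)$. Let $\Theta=HR(i)^2$, so that $\varphi_\xi=\lambda^{-2}\mu^2\Theta\varphi_\xi$. Define
$$g_{\lambda,y'}=\lambda^{-2}\mu^2(1+\mathcal R_\lambda B)\tau_{y'}s,\qquad t_k(\lambda;y,y')=\big\langle(H+\Delta)\Theta g_{\lambda,y'},\,\tau_ys_{k_+}\big\rangle .$$
Since $e_\xi=\int e^{iy'\xi}\tau_{y'}s\,dy'$, we have $s_{k_+}*F_\xi(y)=\int t_k(|\xi|;y,y')e^{iy'\xi}dy'$ for $1/2\le|\xi|\le2$. By (3.6),
$$P_k(\varphi_\xi-e_\xi)=-\iint(P_k\tau_y\mathcal G_{|\xi|})\,t_k(|\xi|;y,y')e^{iy'\xi}\,dy\,dy' .$$
Integration against $(2\pi)^{-1}\widehat{P_0f}(\xi)$ gives (3.7). The integrals converge absolutely by (3.8), which we now prove.

The matrices of $R(i)^2$, $\Theta=R(i)+iR(i)^2$ and $H\Theta=(1+iR(i))^2$ decay exponentially off the diagonal. Hence for $g\in X$ and $r\le1$
$$\|\Theta g\|_{z,r}\lesssim r^{-a}\sum_Qe^{-cd(z,Q)}\|g\|_{L^2(Q)} .$$
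For $a=1$ this uses only $[u]_{z,r}\le r^{-1}[u]_{z,1}$. For $a<1$ it uses Lemma 2.2 with $u_1=R(i)^2g$. Apply (2.1) with $r=2^{-k_+}$. It shows that the functional $g\mapsto\langle(H+\Delta)\Theta g,\tau_ys_{k_+}\rangle$, which does not depend on $\lambda$, has norm on $L^2(Q)$ at most
$$C2^{ak_+}\int\omega_{k_+}(y-z)e^{-cd(z,Q)}d\nu(z).$$
On the other hand, if $c_Q$ is the centre of $Q$, Lemma 3.3 and (3.1) give
$$\|1_Qg_{\lambda,y'}\|_{A^\sigma}\lesssim\omega(y'-c_Q)+\int\omega(y'-z')\,d\nu(z').$$
Multiplying these two bounds and summing over $Q$, we obtain (3.8). ∎

### 3.5 Summation over scales

We use the following theorem of Carbery [4] and Seeger [19]. Suppose that the functions $\eta(|\xi|)m(t\xi)$, $t>0$, are bounded both as Fourier multipliers of $L^q$ and in a Hölder class $C^\varepsilon$, $\varepsilon>0$. Then $m$ is a multiplier of $L^p$ for $|1/p-1/2|<|1/q-1/2|$, with norm controlled by these bounds.

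**Lemma 3.6.** *Let $1<p<\infty$, $|1/p-1/2|<\sigma<1/2$ and $\|m_j\|_{A^\sigma}\le1$. Then for $k\in\mathbb Z$, $h,h'\in\mathbb R^2$ and $f\in\mathcal D_*$*
$$\Big\|\sum_jP_{j+k}\tau_{2^{-j-k_+}h}K\,m_j(2^{-j}|D|)\tau_{-2^{-j}h'}P_jf\Big\|_p\le C\langle h\rangle^2\langle h'\rangle^2\,2^{-2k_+/p-2k_-/p'}\|f\|_p .$$

*Proof.* We may restrict $j$ to one residue class modulo $5$. Let $\tilde\eta\in C_0^\infty((1/4,4))$ equal $1$ on $[1/2,2]$, and put $\tilde P_j=\tilde\eta(2^{-j}|D|)$ and $f_j=m_j(2^{-j}|D|)\tau_{-2^{-j}h'}P_jf$.

The kernel of $e^{is|D|}\tilde P_0$ has $L^1$ norm $O(\langle s\rangle^{1/2})$. By interpolation this operator has norm $O(\langle s\rangle^\sigma)$ in $L^q$ when $|1/q-1/2|=\sigma$. Thus the functions $(\tilde\eta m_j)(|\xi|)$ are bounded multipliers of $L^q$, and they are bounded in $C^\sigma$. By the theorem just quoted, $\sum\pm(\tilde\eta m_j)(2^{-j}|D|)$ is bounded in $L^p$ uniformly in the signs. By Mikhlin's theorem, $\sum\pm\tau_{-2^{-j}h'}P_j$ has norm $O(\langle h'\rangle^2)$. Khinchin's inequality gives
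$$\|(f_j)\|_{L^p(\ell^2)}\lesssim\langle h'\rangle^2\|f\|_p .$$
By the dual of the same Mikhlin estimate, the left side of the lemma is $\lesssim\langle h\rangle^2\|(g_j)\|_{L^p(\ell^2)}$, where $g_j=\tilde P_{j+k}K\tilde P_jf_j$. The same holds with $Kf_j$ in place of $g_j$. Since $K$ is bounded in $L^p(\ell^2)$, this settles the case $|k|\le5$.

Let $|k|>5$. In Fourier variables $K$ has the kernel $(2\pi)^{-2}(|\xi|^2-|\xi'|^2-i0)^{-1}$, which is smooth on the supports concerned. Therefore
$$|g_j(x)|\lesssim4^{-k_-}\omega(2^{j+k}x)\,b_j,\qquad b_j=\int\omega_j|f_j|\,dy .$$
Splitting the plane into dyadic annuli and using Young's inequality for sequences, we get
$$\Big\|\sum_j|g_j|\Big\|_p\lesssim4^{-k_-}2^{-2k/p}\Big(\sum_j4^{-j}b_j^p\Big)^{1/p}.$$
On $A(2^{-j})$ the number $b_j$ is dominated by the Hardy–Littlewood maximal function of $\sup_l|f_l|$. So the last factor is $\lesssim\|(f_j)\|_{L^p(\ell^2)}$. Finally, $4^{-k_-}2^{-2k/p}=2^{-2k_+/p-2k_-/p'}$. ∎

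## 4 Proof of Theorem 1.2

Existence, completeness, absolute continuity and unitarity were proved in §§3.1–3.2.

### 4.1 Proof of statements (1) and (3)

Fix $p$, take $\sigma$ as in Lemma 3.6, and take $a$ as in Lemma 3.5. Apply Lemma 3.5 at scale $2^j$ and return to the original variables. The result is
$$P_{j+k}(W-1)P_j=2^{ak_+}\iint\Omega_{jk}(y,y')\,P_{j+k}\tau_yK\,m_{jk}(2^{-j}|D|;y,y')\,\tau_{-y'}P_j\,dy\,dy',$$
where $\|m_{jk}(\cdot\,;y,y')\|_{A^\sigma}\le C$ and
$$\Omega_{jk}(y,y')=\iint\omega_{j+k_+}(y-z)\,\omega_j(y'-z')\,d\Lambda(z,z').$$
The essential point is that the finite measure $\Lambda$ is the same for all $j$. Substitute $y=z+2^{-j-k_+}h$ and $y'=z'+2^{-j}h'$, and sum over $j$ under the integral sign:
$$\sum_jP_{j+k}(W-1)P_j=2^{ak_+}\int\tau_z\,T_k(z,z',h,h')\,\tau_{-z'}\;\omega(h)\omega(h')\,dh\,dh'\,d\Lambda(z,z').$$
Here $T_k$ is an operator of the form estimated in Lemma 3.6. Therefore, for $f,g\in\mathcal D_*$,
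$$|((W-1)f,g)|\le C\Lambda(\mathbb R^4)\sum_{k\in\mathbb Z}2^{(a-2/p)k_+-2k_-/p'}\,\|f\|_p\|g\|_{p'}.\tag{4.1}$$
Under the conditions of (1) or (3) we may choose $a<\min(1,2/p)$, and the series converges. In the repulsive case the constant depends only on $p$ and $M$. The bound for $W^*$ follows by duality. ∎

### 4.2 Proof of statement (2)

We may assume $t>0$. Since $V\ge0$, the kernel of $(H+\kappa^2)^{-1}$ lies between $0$ and $\mathcal G_{i\kappa}(x-y)$. So $\kappa^2(H+\kappa^2)^{-1}$ has norm $O(\kappa)$ from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$. Taking $\kappa^2=1/t$, we see that $\sum_{4^jt<20}e^{-itH}\eta(2^{-j}\sqrt H)$ has $L^1$–$L^\infty$ norm $O(1/t)$.

Let $T=4^jt\ge20$ and work at scale $2^j$. Let $b\in C_0^\infty((1/2,2))$. The integral $\int e^{\pm iT\lambda^2+i\lambda s}b(\lambda)\,d\lambda$ is $O(T^{-1/2})$. It is $O(T^{-2})$ unless $T/2\le|s|\le5T$, and in that range $|e^{is/T}-1|\gtrsim1$. Given $m\in A^0$, we multiply it by a fixed function in $C_0^\infty((1/3,3))$ equal to $1$ on $[1/2,2]$ and use its Fourier representation. This gives
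$$\Big\|\int e^{\pm iT\lambda^2}b\,m\,d\lambda\Big\|\lesssim T^{-1/2}\|m(\cdot+1/T)-m\|_{A^0([1/3,3])}+T^{-3/2}\|m\|_{A^0}.\tag{4.2}$$

Put $\vartheta(s)=\min(s,1/s)^{1/2}$. By (3.5), the $(Q,Q')$ entry of $\mathcal R^0_{\lambda+1/T}-\mathcal R^0_\lambda$ has $A^0$ norm
$$\lesssim\langle d\rangle^{-1/2}\min(1,\langle d\rangle/T)=T^{-1/2}\vartheta(\langle d\rangle/T),\qquad d=d(Q,Q').$$
Let $w(Q)=\int e^{-cd(y,Q)}d\nu(y)$. By Lemma 3.3 and (3.1), the entries $(1+\mathcal R_\lambda B)_{QQ_1}$ and $(1+B\mathcal R_\lambda)_{Q_1Q}$ have $A^0$ norm $\lesssim\delta_{QQ_1}+w(Q_1)$. We now use Stone's formula, in which $R(\lambda^2+i0)=\mu^{-2}\mathcal R_\lambda-\mu^{-1}$ and $R(\lambda^2-i0)$ is its adjoint. With (3.4) and (4.2) it yields
$$\big\|(e^{-iTH}b(\sqrt H))_{QQ'}\big\|\lesssim T^{-3/2}+T^{-1}\sum_{Q_1,Q_2}(\delta_{QQ_1}+w(Q_1))\,\vartheta\Big(\frac{\langle d(Q_1,Q_2)\rangle}T\Big)(\delta_{Q_2Q'}+w(Q_2)).$$

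Take $b=(\lambda^2+1)^2\eta$ and multiply on both sides by $(H+1)^{-1}$, whose kernel is dominated by $\mathcal G_i$. Since $\vartheta(ss')\le\vartheta(s)\max(s',1/s')^{1/2}$, the kernel of $e^{-iTH}\eta(\sqrt H)$ at $(x,x')$ is
$$\lesssim T^{-3/2}+T^{-1}\iint\vartheta(|y-y'|/T)\,d(\delta_x+\nu)(y)\,d(\delta_{x'}+\nu)(y').$$
In the original variables, the kernel of $e^{-itH}\eta(2^{-j}\sqrt H)$ is therefore bounded by
$$\frac Ct\Big((4^jt)^{-1/2}+\iint\vartheta\Big(\frac{|y-y'|}{2^jt}\Big)d(\delta_x+V)(y)\,d(\delta_{x'}+V)(y')\Big).$$
As $\sup_s\sum_j\vartheta(2^{-j}s)<\infty$, the sum over $4^jt\ge20$ is at most $C(M)/t$. ∎

### 4.3 Proof of statement (4)

For $1<p<2$ the series (4.1) converges with $a=1$, and $W$ is an isometry in $L^2$.

Let $\psi$ be a $p$-wave resonance with vector $b$, and suppose that $W$ is bounded in $L^p$ for some $2<p<\infty$. Put $a=2/p$. Choose compactly supported $g_1,\dots,g_d\in L^2$ which separate the points of $Z$. Then $W^*g_l\in L^{p'}$. By Lemma 3.4 and the Hausdorff–Young inequality, $\xi\mapsto(g_l,\varphi_\xi)$ belongs to $L^p$.

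The function $|\xi|^{-a}$ is not in $L^p$ near $0$ in any sector. So there are $\xi_n\to0$ such that
$$\xi_n/|\xi_n|\to\theta,\qquad b\cdot\theta\ne0,\qquad\max_l|(g_l,\varphi_{\xi_n})|\le\rho_n^a,\quad\rho_n=1/|\xi_n| .$$
Fix a radial $\chi\in C_0^\infty(D(0,2))$ equal to $1$ on $D(0,1)$, and put $v_n=\chi(\cdot/\rho_n)\varphi_{\xi_n}$. We have $\|\varphi_{\xi_n}\|_{0,3\rho_n}\lesssim1$, so Theorem 1.5 gives $z_n\in Z$ with $\|v_n-z_n\|_{(a)}\lesssim\rho_n^a$. It follows that $(g_l,z_n)=O(\rho_n^a)$, and hence $\|v_n\|_{(a)}\lesssim\rho_n^a$. Thus $\phi_n=\varphi_{\xi_n}(\rho_n\cdot)$ satisfies
$$[\phi_n]_{0,r}\lesssim r^{-a},\qquad1/\rho_n\le r\le1.\tag{4.3}$$

Use (3.6) and argue as in case (b) of Lemma 3.2. A subsequence of $\phi_n$ converges weakly in $L^2_{\rm loc}$, and strongly off the origin, to $e_\theta+c\,\mathcal G_1$ for a constant $c$. By (1.4) and Lemma 2.1 (1), $\psi_n=\rho_n\psi(\rho_n\cdot)$ converges off the origin to $\psi_\infty=b\cdot x/|x|^2$, strongly in $L^2_{\rm loc}$ and weakly in $H^1_{\rm loc}$.

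Pair the equation $(H-|\xi_n|^2)\varphi_{\xi_n}=0$ with $\chi(\cdot/\rho_n)\psi$. This gives
$$\int\phi_n(\chi\psi_n+2\nabla\chi\cdot\nabla\psi_n+\psi_n\Delta\chi)\,dx=0 .$$
By (4.3) and (1.4), the disc $D(0,\delta)$ contributes $O(\delta^{1-a})$ for large $n$. So we may pass to the limit and obtain
$$\int(e_\theta+c\,\mathcal G_1)\Psi\,dx=0,\qquad\Psi=\chi\psi_\infty+2\nabla\chi\cdot\nabla\psi_\infty+\psi_\infty\Delta\chi .$$
The function $\Psi$ is odd, so $\mathcal G_1$ contributes nothing. As distributions, $(\Delta+1)(\chi\psi_\infty)=\Psi+2\pi b\cdot\nabla\delta_0$. Pairing this with $e_\theta$ gives $\int e_\theta\Psi\,dx=2\pi i\,b\cdot\theta\ne0$, a contradiction. ∎

## 5 Proof of Theorem 1.3

For real $U\in C_0^\infty$ let $W(U)$ be the wave operator $W^-$ of $H_0+U$, and let $n_p(U)\le\infty$ be its norm in $L^p$. This norm is lower semicontinuous under strong convergence in $L^2$. Let $\mathbf e=(1,0)$.

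**Step 1. Potentials with large $n_p$.** We use a high velocity limit in the spirit of [8]. Let $U\ne0$ have constant sign and let $\hat g\in C_0^\infty$. With $s=2nt$, the function
$$g_n(s)=e^{-inx_1}e^{itH_0}e^{-it(H_0+2nU)}W(2nU)e^{inx_1}g$$
solves $i\partial_sg_n=U_{n,s}g_n$ with $g_n(-\infty)=g$, where $U_{n,s}=e^{isH_0/2n}U(\cdot+s\mathbf e)e^{-isH_0/2n}$. Put $g(s)=\exp(-i\int_{-\infty}^sU(\cdot+s'\mathbf e)ds')\,g$. Then
$$\|g_n(2n)-g(2n)\|_2\le\int_{-\infty}^{2n}\|(U_{n,s}-U(\cdot+s\mathbf e))g(s)\|_2\,ds .$$
The integrand tends to $0$ for each $s$, and it is $O(\langle s\rangle^{-2})$ uniformly for large $n$. For $|s|\le2n$ this bound holds because $g(s)$ is bounded in the Schwartz space. For $s<-2n$ it follows from $\|g(s)-g\|_2=O(s^{-2})$ and non-stationary phase. So the integral tends to $0$.

We have $e^{-iH_0}e^{inx_1}=I_ne^{-iH_0}$, where $I_n$ is a modulated translation and hence an isometry of every $L^p$. Put $\Phi(x_2)=\int U\,dx_1$. By the intertwining property,
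$$I_n^{-1}W(2nU)I_n\to e^{-iH_0}e^{-i\Phi(x_2)}e^{iH_0}=e^{ix_2^2/4}e^{-i\Phi(-2D_2)}e^{-ix_2^2/4}$$
strongly. By Hörmander [11, Theorem 1.15], if $\Phi\in C^2$ is real and not affine and $p\ne2$, the $L^p$ multiplier norm of $e^{-iT\Phi}$ tends to $\infty$ with $T$. Replace $U$ by $TU$. We find potentials of either sign for which $n_p$ is as large as we wish at any two given exponents $p\ne2$.

**Step 2. Making the potential small.** Suppose that $U_k$ and $U$ are supported in a fixed disc and $H_0+U_k\to H_0+U$ in the strong resolvent sense. If $\chi\in C_0^\infty$ equals $1$ on that disc, then
$$W(U_k)f=(1-\chi)f+i\int_{-\infty}^0e^{it(H_0+U_k)}[H_0,\chi]e^{-itH_0}f\,dt,\qquad f\in\mathcal D_* .$$
So $W(U_k)\to W(U)$ strongly, and $\liminf n_p(U_k)\ge n_p(U)$.

(a) Let $U\ge0$ and $q>1$. There are smooth $\mathbb Z^2$-periodic functions $\varrho\ge0$ of mean one whose $L^{1,q}$ norm on the unit square is arbitrarily small: smooth and normalize $\min(L,1/x_1)$ for large $L$. The functions $U_k=U\varrho(k\,\cdot)$, $k\in\mathbb N$, are then uniformly small in $L^{1,q}$. They converge weakly* to $U$ in $L^\infty$, which implies resolvent convergence by local compactness.

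(b) Let $U=-w\le0$. Let $G\ge0$ be periodic with $\Delta G=1-\sum_{n\in\mathbb Z^2}\delta_n$, let $G_k$ be its mollification at scale $e^{-k^3}$, and put $g_k=k^{-2}G_k(k\,\cdot)$. Then $\Delta g_k=1-\varrho_k$, where $\varrho_k\ge0$ has mean one and $g_k\gtrsim k$ on its support. Put $h=1+wg_k\ge1$ and
$$U_k=U+\frac{\Delta h}h=\frac{-w^2g_k+2\nabla w\cdot\nabla g_k+g_k\Delta w-w\varrho_k}h .$$
Then $\|U_k\|_1=O(1/k)$ and $\|h-1\|_2\to0$.

For $\phi\in C_0^\infty$ put $f=(1-\Delta)\phi$ and $h\phi_k=(H_0+\Delta h/h+1)^{-1}(f/h)$. This means that $-\nabla\cdot h^2\nabla\phi_k+h^2\phi_k=f$. Testing with $\phi_k-\phi$ gives $\|h(\phi_k-\phi)\|_2\le C_\phi\|h-1/h\|_2\to0$. So $H_0+\Delta h/h\to H_0$, and hence $H_0+U_k\to H_0+U$, in the strong resolvent sense.

**Step 3. Assembling the pieces.** Let $p_n^\pm=2\pm1/(n+1)$. By Steps 1 and 2 there are $U_n\in C_0^\infty$ with $n_{p_n^\pm}(U_n)>n$. For $V_1$ we take them non-negative with $\|U_n\|_{L^{1,1+1/n}}\le2^{-n^2}$, and for $V_2$ we take $\|U_n\|_1\le2^{-n}$. Scaling preserves these properties, so we may also assume $\|U_n\|_\infty\le2^{-n}$.

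Let $\mathcal E$ be the space of $f$ with $\hat f\in C_0^\infty(\{\xi_2\ne0\})$. It is dense in each $L^p\cap L^2$, so the lower bounds are witnessed by some $f_n^\pm\in\mathcal E$. For $f\in\mathcal E$, non-stationary phase gives
$$\int_{\mathbb R}\|(\tau_{s\mathbf e}U_m)e^{-itH_0}f\|_2\,dt\to0\qquad(|s|\to\infty).\tag{5.1}$$
Put $V=\sum_m\tau_{s_m\mathbf e}U_m$, with $s_m$ increasing rapidly. Then $V$ is smooth and bounded and lies in the required spaces. By (5.1) and Cook's method, applied to a countable dense subset of $\mathcal E$, its wave operators exist.

Let $Z_n=\tau_{-s_n\mathbf e}V-U_n$ and $H_n=H_0+U_n$. For $f=f_n^\pm$ the difference $W(U_n+Z_n)f-W(U_n)f$ equals
$$-i\int_{-\infty}^0\big(e^{it(H_n+Z_n)}Z_n+(e^{it(H_n+Z_n)}-e^{itH_n})U_n\big)e^{-itH_0}f\,dt .$$
By (5.1) and dominated convergence, it is as small as we wish once each $|s_m-s_n|$, $m\ne n$, exceeds a number depending on $m$ and $n$. So the $s_m$ can be chosen inductively so that $W(V)$ has norm greater than $n$ in $L^{p_n^\pm}$ for all $n$. By interpolation with $L^2$, it is then unbounded for every $p\ne2$. ∎

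## Appendix

**Lemma A.** *Let $\lambda>0$, $u\in X$ and $F=-(\Delta+\lambda^2)u$. Suppose that for a finite measure $\nu\ge0$ and all small $r>0$*
$$|\langle F,v\rangle|\le\int[u]_{y,r}\{v\}_{y,r}\,d\nu(y),\qquad v\in C_0^\infty,\tag{A.1}$$
*and that $u=\mathcal G_\lambda*F=\mathcal G_{-\lambda}*F$. Then $u=0$.*

The order of the steps (decay, compact support, vanishing) is the usual one; see [15]. Subtracting partial waves from the Green function follows Sawyer [17], and the use of linear weights follows [14].

*Proof.* By scaling we may take $\lambda=1$. Each step uses the following observation. Let $r\le1$ be small and let $h$ satisfy $r|\nabla h|\le c_0$. Let $E$ satisfy $-(\Delta_y+1)E(x,y)=\delta(y-x)$ and, with $A\ge1$,
$$|E(x,y)|\le Ae^{h(y)-h(x)}\big(1+\log_+(r/|x-y|)\big).\tag{A.2}$$
For $g$ supported in $D(x,r)$ with $\|g\|_2=1/r$, put $v=\int g(x')E(x',\cdot)\,dx'$. Interior elliptic estimates give $\{v\}_{y,r}\le CAe^{h(y)-h(x)}$ with $C=C(c_0)$. If $\langle u,g\rangle=\langle F,v\rangle$ for all such $g$, then (A.1) shows that $U(x)=e^{h(x)}[u]_{x,r}$ satisfies $U(x)\le CA\int U\,d\nu$. Consequently,
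$$\sup U<\infty\ \text{ and }\ CA\,\nu(S)\le\tfrac12\quad\Longrightarrow\quad\sup U\le2CA\int_{\mathbb R^2\setminus S}U\,d\nu.\tag{A.3}$$

**Step 1. The function $u$ decays faster than any exponential.** We fix $r$ and use two families of radial weights:
$$\text{(i)}\ \ h(s)=n\log(1+\min(s,T)),\qquad\text{(ii)}\ \ h(s)=n\log(1+\tau s/n).$$
Put $n_L=n$ in case (i) and $n_L=Lh'(L)$ in case (ii). In both cases $sh'(s)\le n_L$ for $s\le L$. In case (ii), moreover, $sh'(s)\ge n_L$ for $s\ge L$. Constants may depend on $n$ in case (i) and on $\tau$ in case (ii), but not on the other parameter. Let $m_L=(L^2+n_L^2)^{1/2}$, so that $L\le m_L\lesssim L$ for $L\ge2$.

For $|x|<2$ take $E=\mathcal G_1(x-y)$. For $|x|=L\ge2$ and $|y|=s$ take
$$E(x,y)=\mathcal G_1(x-y)-\frac i4\sum_{|m|\le m_L}H_m^{(1)}(L)J_m(s)e^{im(\arg x-\arg y)} .$$
The hypothesis gives $J_0(|\cdot|)*F=0$. By Graf's addition formula, $F$ annihilates each $J_m(|y|)e^{-im\arg y}$. So $\langle u,g\rangle=\langle F,v\rangle$.

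To prove (A.2) we use a consequence of Olver's uniform asymptotics [16, Ch. 11, §10]. For integers $m\ge0$ and $s>0$ with $\max(m,s)\ge1$,
$$|J_m(s)|\lesssim a_m(s)e^{-S_m(s)},\qquad|H^{(1)}_m(s)|\lesssim a_m(s)e^{S_m(s)},$$
where
$$a_m(s)=\big((m+s)(1+|m-s|)\big)^{-1/4},\qquad S_m(s)=\int_s^\infty(m^2-t^2)_+^{1/2}\frac{dt}t .$$

Let $s\ge L-1$. The term $\mathcal G_1$ satisfies (A.2), and $\sum_{m\le m_L}a_m(L)a_m(s)\lesssim1$ by Schwarz's inequality. For $m\le m_L$ we have
$$S_m(L)-S_m(s)\le n_L\log_+(\min(s,m_L)/L)\le h(s)-h(L)+C,$$
and (A.2) follows.

Let $s\le L-1$. By Graf's formula, $E$ is the corresponding sum over $|m|>m_L$. For $m>m_L$ we have $a_m(s)\lesssim a_m(L)$ and $(m^2-L^2)^{1/2}\ge n_L+m-m_L$. Hence
$$S_m(s)-S_m(L)\ge(n_L+m-m_L)\log(L/s)\ge h(L)-h(s)+(m-m_L)/L .$$
Since $\sum_{m>m_L}a_m(L)^2e^{-(m-m_L)/L}\lesssim1$, (A.2) follows again.

Apply (A.3) with $S$ the exterior of a large disc. Letting $T\to\infty$ in (i) shows that $[u]_{x,r}$ decays faster than any power of $|x|$. So $U$ is bounded for the weights (ii). Letting $n\to\infty$ gives $[u]_{x,r}\le C_\tau e^{-\tau|x|}$ for all $\tau$.

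**Step 2. The function $u$ has compact support.** We use Faddeev's Green function [10]. For a unit vector $\theta$ and $0\le\varepsilon\le1$ let
$$k_\varepsilon(x)=\frac1{(2\pi)^2}\int\frac{e^{ix\xi}\,d\xi}{|\xi|^2-2i\theta\cdot\xi-1-\varepsilon}.$$
The denominator has two non-degenerate zeros, and its reciprocal differs from $(1+|\xi|^2)^{-1}$ by a function of uniformly bounded $L^1$ norm. So $|k_\varepsilon(x)|\lesssim1+\log_+(1/|x|)$.

Take $h=\tau\theta\cdot x$, $r=1/\tau$ and $E(x,y)=e^{\tau\theta\cdot(y-x)}k_{\tau^{-2}}(\tau(y-x))$. Then (A.2) holds with an absolute constant $A$. By Step 1 we may truncate $v$ and integrate by parts, which justifies both $\langle u,g\rangle=\langle F,v\rangle$ and the use of (A.1).

Apply (A.3) with $S=\{\theta\cdot x>R\}$, where $R$ is large and independent of $\tau$ and $\theta$. Since $[u]_{y,1/\tau}\lesssim\tau$, we get $[u]_{x,1/\tau}\lesssim\tau e^{\tau(R-\theta\cdot x)}$. Letting $\tau\to\infty$ shows that $u=0$ on $S$.

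**Step 3. The function $u$ vanishes.** Suppose that $\Sigma=\operatorname{supp}u$ is not empty. If we add to $\nu$ the Lebesgue measure on a bounded neighbourhood of $\Sigma$, then (A.1) holds for $-\Delta u$ in place of $F$. We now use the observation with $\Delta$ in place of $\Delta+1$.

Let $\varepsilon_0>0$ be a small absolute constant. The set $\partial\Sigma$ is infinite, and $\nu$ has only finitely many atoms of mass at least $\varepsilon_0$. Choose $z_0\notin\Sigma$ close to a boundary point which is not such an atom, and let $z_1$ be a point of $\Sigma$ nearest to $z_0$. Then $\nu(\{z_1\})<\varepsilon_0$.

Put $d=|z_1-z_0|$ and, in complex notation, $\Phi(y)=(z_1-z_0)/(y-z_0)$. On $\Sigma$ we have $\operatorname{Re}\Phi\le1$, with equality only at $z_1$. With $\theta=(1,0)$, take
$$h=\tau\operatorname{Re}\Phi,\qquad r=d/\tau,\qquad E(x,y)=e^{h(y)-h(x)}k_0\big(\tau(\Phi(y)-\Phi(x))\big).$$
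Only points within distance $d/2$ of $\Sigma$ matter. There $-\Delta_yE=\delta(y-x)$ by conformal invariance, and $r|\nabla h|\le4$. Since
$$\tau|\Phi(x)-\Phi(y)|=\frac{|x-y|}r\cdot\frac{d^2}{|x-z_0||y-z_0|},$$
(A.2) holds with $A$ independent of $\tau$. It holds with an absolute constant if $x,y\in D(z_1,d/2)$.

Hence, for a small disc $S$ about $z_1$ and all large $\tau$,
$$\sup_SU\le\tfrac12\sup_SU+C\int_{\mathbb R^2\setminus S}U\,d\nu .$$
Outside $S$ we have $U\lesssim\tau e^{(1-\delta)\tau}$ for some $\delta>0$, so the same bound holds on $S$. Letting $\tau\to\infty$, we find that $u=0$ where $\operatorname{Re}\Phi>1-\delta$. This set is a neighbourhood of $z_1\in\Sigma$, a contradiction. ∎

## References

[1] S. Albeverio, F. Gesztesy, R. Høegh-Krohn and H. Holden, *Solvable Models in Quantum Mechanics*, 2nd ed., AMS Chelsea, 2005.

[2] M. Beceanu and M. Goldberg, Schrödinger dispersive estimates for a scaling-critical class of potentials, Comm. Math. Phys. 314 (2012).

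[3] M. Beceanu and W. Schlag, Structure formulas for wave operators under a small scaling invariant condition, arXiv:1701.03015.

[4] A. Carbery, Variants of the Calderón–Zygmund theory for $L^p$-spaces, Rev. Mat. Iberoamericana 2 (1986).

[5] H. Cheng, C. Miao and X. Yao, Endpoint mapping properties of wave operators for two-dimensional Schrödinger operators, arXiv:2608.30602.

[6] J.-M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schrödinger operators, Comm. Math. Phys. 34 (1973).

[7] H. D. Cornean, A. Michelangeli and K. Yajima, Two-dimensional Schrödinger operators with point interactions: threshold expansions, zero modes and $L^p$-boundedness of wave operators, Rev. Math. Phys. 31 (2019).

[8] V. Enss and R. Weder, The geometrical approach to multidimensional inverse scattering, J. Math. Phys. 36 (1995).

[9] M. B. Erdoğan, M. Goldberg and W. R. Green, On the $L^p$ boundedness of wave operators for two-dimensional Schrödinger operators with threshold obstructions, J. Funct. Anal. 274 (2018).

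[10] L. D. Faddeev, Growing solutions of the Schrödinger equation, Dokl. Akad. Nauk SSSR 165 (1965).

[11] L. Hörmander, Estimates for translation invariant operators in $L^p$ spaces, Acta Math. 104 (1960).

[12] A. Jensen and K. Yajima, A remark on $L^p$-boundedness of wave operators for two-dimensional Schrödinger operators, Comm. Math. Phys. 225 (2002).

[13] C. Kenig and N. Nadirashvili, A counterexample in unique continuation, Math. Res. Lett. 7 (2000).

[14] C. Kenig, A. Ruiz and C. Sogge, Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators, Duke Math. J. 55 (1987).

[15] H. Koch and D. Tataru, Carleman estimates and absence of embedded eigenvalues, Comm. Math. Phys. 267 (2006).

[16] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.

[17] E. Sawyer, Unique continuation for Schrödinger operators in dimension three or less, Ann. Inst. Fourier 34 (1984).

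[18] W. Schlag, Dispersive estimates for Schrödinger operators in dimension two, Comm. Math. Phys. 257 (2005).

[19] A. Seeger, Some inequalities for singular convolution operators in $L^p$-spaces, Trans. Amer. Math. Soc. 308 (1988).

[20] A. Teta, Quadratic forms for singular perturbations of the Laplacian, Publ. RIMS 26 (1990).

[21] K. Yajima, $L^p$-boundedness of wave operators for two-dimensional Schrödinger operators, Comm. Math. Phys. 208 (1999).

[22] K. Yajima, $L^p$-boundedness of wave operators for 2D Schrödinger operators with point interactions, arXiv:2006.09636.

[23] K. Yajima, The $L^p$-boundedness of wave operators for two dimensional Schrödinger operators with threshold singularities, arXiv:2008.07906.
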